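# Sharp $C^1$ and $C^{1,\beta}$ linearization in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every hyperbolic matrix $A\in GL(d,\mathbb R)$ and every modulus of continuity $\omega$, we decide whether all $C^{1,\omega}$ germs with linear part $A$ are $C^1$ linearizable. The criterion is one weighted Dini condition, with two exponents given explicitly by the Jordan form of $A$. This extends the planar characterization of Tong and Li to all dimensions. For $C^{1,\alpha}$ germs we also find the optimal Hölder exponent of the derivative of the conjugacy.

## 1. Introduction

A *modulus* is a continuous, nondecreasing, concave function $\omega:[0,\infty)\to[0,\infty)$ that vanishes exactly at $0$. Let $C^{1,\omega}(A)$ be the set of $C^1$ germs $F:(\mathbb R^d,0)\to(\mathbb R^d,0)$ with $DF(0)=A$ and
$$\|DF(x)-DF(y)\|\le L\,\omega(|x-y|)$$
for some $L$. For $\omega(t)=t^\alpha$ we write $C^{1,\alpha}(A)$. A *linearization* of $F$ is a local diffeomorphism $\Phi$ fixing $0$ with $\Phi\circ F=A\Phi$.

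For $a,b\ge0$ consider the condition
$$\mathrm D(a,b):\qquad \int_0^1\frac{\omega(t)}{t^{1+a}}\Big(\log\frac et\Big)^{b}\,dt<\infty .$$
We order pairs $(a,b)$ lexicographically, so a larger pair gives a stronger condition. By concavity, $\mathrm D(1,b)$ never holds.

### Known results

**In the plane.** Zhang and Zhang [ZZ1, ZZ2] found the sharp Hölder threshold and the sharp Hölder exponent of the conjugacy. Tong and Li [TL], building on earlier work of Tong, Xu and Li, treated all moduli. They proved that the exact criterion is:

- $\mathrm D(1-\log|\lambda_2|/\log|\lambda_1|,\,0)$ for contractions with real eigenvalues $|\lambda_1|\le|\lambda_2|$ and diagonal linear part;
- $\mathrm D(0,0)$ for foci and saddles;
- $\mathrm D(0,2)$ for a Jordan block.

They also found the optimal modulus of the conjugacy. They left higher dimensions open, and asked how the logarithmic exponent depends on the Jordan blocks.

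**In higher dimensions.** Hartman [H] proved that $C^{1,1}$ contractions are $C^1$ linearizable. Lu, Zhang and Zhang [LZZ] proved this for $C^{1,\alpha}$ contractions with $\alpha$ above a spectral constant. Newhouse [N] treated $C^{1,\alpha}$ saddles under a bunching condition.

Belitskii [B1] stated that $C^{1,1}$ suffices whenever the eigenvalues satisfy $|\lambda_i|\ne|\lambda_j||\lambda_k|$ for $|\lambda_j|<1<|\lambda_k|$. This nonresonance condition cannot be dropped [H, B2]. Zhang, Lu and Zhang [ZLZ] point out that Belitskii's proof assumes that the spectral subspaces are invariant under $F$, and they prove his statement for $C^2$ maps.

Zhang, Zhang and Jarczyk [ZZJ] gave Hölder exponents for the conjugacy of $C^{1,1}$ maps under spectral gap conditions, and proved them sharp in the plane.

### New results

Let $A$ be hyperbolic, and let
$$\chi_1<\dots<\chi_s<0<\chi_{s+1}<\dots<\chi_m\qquad(0\le s\le m)$$
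be the distinct values of $\log|\lambda|$ over its eigenvalues. Let $p_i+1$ be the largest size of a complex Jordan block with $\log|\lambda|=\chi_i$. For indices $u,i,v$ put
$$\tau(u,i,v)=\big(a,\ p_i+p_v+a\,p_u\big),\qquad\text{where } a=\frac{|\chi_v-\chi_i|}{|\chi_u|}.$$
Define $(\alpha_A,\gamma_A)$ to be the largest of the following pairs:

- $\tau(1,1,s)$, if $s\ge1$;
- $\tau(m,m,s+1)$, if $s<m$;
- $\min\{\tau(j,i,k),\tau(k,i,j)\}$, for each $j<i<k$ with $j\le s<k$.

**Theorem 1.** *Let $A\in GL(d,\mathbb R)$ be hyperbolic and let $\omega$ be a modulus. Every $F\in C^{1,\omega}(A)$ has a $C^1$ linearization if and only if*
$$\int_0^1\frac{\omega(t)}{t^{1+\alpha_A}}\Big(\log\frac et\Big)^{\gamma_A}dt<\infty .$$

Write $\chi^\pm=\max(\pm\chi,0)$ and set
$$\beta_A(\alpha)=\min\left\{\alpha,\ \min_{\substack{1\le i\le m\\ 1\le j<k\le m}}\ \max\left(\frac{\chi_i-\chi_k+\alpha\chi_j^-}{\chi_k+\chi_j^-},\ \frac{\chi_j-\chi_i+\alpha\chi_k^+}{\chi_k^+-\chi_j}\right)\right\}.$$

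**Theorem 2.** *Let $A$ be hyperbolic and $\alpha_A<\alpha\le1$. Then $\beta_A(\alpha)>0$, and:*

1. *If $0<\beta<\beta_A(\alpha)$, every $F\in C^{1,\alpha}(A)$ has a $C^{1,\beta}$ linearization.*
2. *If $\beta_A(\alpha)<\beta\le1$, some $F\in C^{1,\alpha}(A)$ has no $C^{1,\beta}$ linearization.*

For $d=2$, Theorem 1 gives the criteria of [TL]. Here are some consequences in higher dimensions.

- **Contractions.** One has $\alpha_A=1-\chi_m/\chi_1$ and $\gamma_A=(1+\alpha_A)p_1+p_m$. If all eigenvalues have the same modulus and the largest Jordan block has size $q$, the criterion is $\mathrm D(0,2q-2)$. This answers the question in [TL].
- **Nonresonant saddles.** By (2.2) below, $\alpha_A<1$ exactly when Belitskii's condition holds. So we obtain his $C^{1,1}$ statement with no invariance assumption, and lower $C^{1,1}$ to the exact threshold.
- **A threshold not seen in any invariant plane.** For $A=\operatorname{diag}(e^{-4},e^{-2},e^{3})$ the criterion is $\mathrm D(2/3,0)$, and $\beta_A(\alpha)=(3\alpha-2)/7$. The three coordinate planes have Hölder thresholds $1/2$, $0$ and $0$.

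If $A$ is not hyperbolic, no modulus suffices, because the example $F(x)=(1+|x|_2^2)Ax$ of [TL] works in every dimension. Indeed, $A$ has arbitrarily small orbits that stay away from $0$. But if $0<\delta\le|F^nx|_2\le r$ for all $n\ge0$, then the eigenvalue modulus $\lim|A^nx|^{1/n}$ lies in $[(1+r^2)^{-1},1)$, which is impossible for small $r$.

We do not treat the endpoint $\beta=\beta_A(\alpha)$, or the optimal modulus of the conjugacy for non-Hölder $\omega$.

**Method.** Splitting the nonlinearity and summing each piece forward or backward goes back to Sternberg [S] and Belitskii [B1]. The main point here is a norm in which this splitting survives composition with the unknown conjugacy (Lemmas 4 and 5). No invariant manifold has to be straightened. The counterexamples for Theorem 1 place bumps along an orbit, as in the Jordan example of [TL].

## 2. Preliminaries

Let $\mathbb R^d=E_1\oplus\dots\oplus E_m$ be the spectral splitting, with projections $P_i$. Put $Q_{jk}=P_j+\dots+P_k$, with $Q_{jk}=0$ if $j>k$.

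Fix $\eta>0$ with $2\eta$ smaller than all $|\chi_i|$ and all $\chi_{i+1}-\chi_i$. Choose norms on the $E_i$ with
$$e^{\chi_i-\eta}|x|\le|Ax|\le e^{\chi_i+\eta}|x|,$$
and put $|x|=\max_i|P_ix|$. Let $B$ be the closed unit ball and $\theta=\max_ie^{\eta-|\chi_i|}<1$. Then
$$x,\,A^tx\in B,\quad 0\le n\le t\quad\Longrightarrow\quad|A^nx|\le\theta^{\min(n,t-n)}.\tag{2.1}$$

Fix a smooth function $\zeta:\mathbb R^d\to[0,1]$, supported in the interior of $B$ and equal to $1$ near $0$. We write $\|\cdot\|_\Omega$ for the supremum norm on $\Omega$ and $[\cdot]_{\beta,\Omega}$ for the Hölder seminorm. In Sections 3, 4 and 6, the constants in $\lesssim$ depend only on $A$, the choices above, and the fixed exponents.

For $n\in\mathbb Z$ put $\langle n\rangle=1+|n|$ and $N_i(n)=e^{n\chi_i}\langle n\rangle^{p_i}$. Then
$$\|A^nP_i\|\asymp N_i(n),\qquad N_i(n+t)\le N_i(n)N_i(t),$$
and $\|A^nQ_{jk}\|\lesssim N_k(n)$ for $n\ge0$.

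Replacing $A$ by $A^{-1}$ changes the signs of the $\chi_i$ and reverses their order. We call the resulting version of a statement its *mirror*. The numbers $\alpha_A,\gamma_A,\beta_A(\alpha)$ do not change. Also $F\in C^{1,\omega}(A)$ if and only if $F^{-1}\in C^{1,\omega}(A^{-1})$, and these two germs have the same linearizations.

For $j\le s<k$ and $j\le i\le k$, the first entries of $\tau(j,i,k)$ and $\tau(k,i,j)$ are
$$1-\frac{\chi_i-\chi_j-\chi_k}{|\chi_j|}\qquad\text{and}\qquad1+\frac{\chi_i-\chi_j-\chi_k}{\chi_k}.\tag{2.2}$$
Hence $\alpha_A\le1$. Equality holds exactly when there is a *resonance*, meaning $\chi_i=\chi_j+\chi_k$ with $j\le s<k$.

**Lemma 3.** *Let $j\le s$ and $j\le i\le k$.*

*(a) The series $\sum_{n\ge0}N_i(-n)N_k(n)\,\omega(\|A^nP_j\|)$ converges if and only if $\mathrm D(\tau(j,i,k))$ holds.*

*(b) If $k\le s$, or if $k>s$ and $\chi_i>\chi_j+\chi_k$, then $\tau(j,i,k)\le(\alpha_A,\gamma_A)$.*

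*Proof.* (a) Let $(a,b)=\tau(j,i,k)$ and $t_n=\|A^nP_j\|$. The ratios $t_{n+1}/t_n$ stay in a compact subset of $(0,1)$, and $\log(e/t_n)\asymp\langle n\rangle$. So the integral over $[t_{n+1},t_n]$ is comparable to
$$\omega(t_n)\,t_n^{-a}\langle n\rangle^b\asymp\omega(t_n)\,e^{n(\chi_k-\chi_i)}\langle n\rangle^{p_i+p_k}.$$

(b) If $k\le s$, then $a\le1-\chi_k/\chi_j\le1-\chi_s/\chi_1$, with equality throughout only for $(j,i,k)=(1,1,s)$.

If $k>s$, then $i>j$. For $i<k$ use (2.2). For $i=k$ the pair is $(0,2p_k)=\tau(k,k,k)$, and the mirror of the first case applies. ∎

It follows that $\beta_A(\alpha)>0$ when $\alpha_A<\alpha\le1$. Indeed, all denominators in its definition are positive. One of the two numerators is clearly positive if $i\notin[j,k]$. If $j\le i\le k$, one is positive by Lemma 3(b) or its mirror, since there is no resonance.

## 3. The conjugacy equation

### The linear equation

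Let $\mathcal G$ be the space of $C^1$ maps $g:\mathbb R^d\to\mathbb R^d$ that vanish outside $B$ and have $g(0)=0$, $Dg(0)=0$. For $j\le k$ put
$$\delta^+_{jk}g=g\circ Q_{jk}-g\circ Q_{j+1,k},\qquad\delta^-_{jk}g=g\circ Q_{jk}-g\circ Q_{j,k-1},$$
$$\Delta_{jk}=\delta^+_{jk}-\delta^+_{j,k-1}=\delta^-_{jk}-\delta^-_{j+1,k},$$
where $\delta^\pm_{jk}=0$ for $j>k$. Telescoping gives
$$\sum_{l=j}^k\Delta_{jl}=\delta^+_{jk},\qquad\sum_{j\le k}\Delta_{jk}g=g.$$

A *system of thresholds* is a family of real numbers $(\mu_{jk})_{j\le k}$ that is nondecreasing in each index and avoids all the $\chi_i$. Given one, define $Rg=\sum_{j\le k}h_{jk}$ on $B$ by
$$h_{jk}=-\sum_{i:\,\chi_i>\mu_{jk}}\ \sum_{n\ge0}A^{-n-1}P_i(\Delta_{jk}g)\circ A^n+\sum_{i:\,\chi_i<\mu_{jk}}\ \sum_{n\ge1}A^{n-1}P_i(\Delta_{jk}g)\circ A^{-n}.\tag{3.1}$$

For a matrix-valued function $\Gamma$ and $n\ge0$ define
$$T^+_{jk,n}\Gamma(x)=\Gamma(A^nQ_{jk}x)A^nQ_{jk}-\Gamma(A^nQ_{j+1,k}x)A^nQ_{j+1,k}.$$
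Define $T^-_{jk,n}$ in the same way, with $A^{-n}$ and $Q_{j,k-1}$ in place of $A^n$ and $Q_{j+1,k}$. Thus $T^\pm_{jk,n}Dg=D[(\delta^\pm_{jk}g)\circ A^{\pm n}]$. For continuous $\Gamma$ vanishing outside $B$, put
$$\|\Gamma\|_*=\|\Gamma\|_B+\sum_{j\le k}\sum_{n\ge0}\Big(\sum_{i:\,\chi_i>\mu_{jk}}N_i(-n)\|T^+_{jk,n}\Gamma\|_B+\sum_{i:\,\chi_i<\mu_{jk}}N_i(n)\|T^-_{jk,n}\Gamma\|_B\Big).$$

Whenever a pair $j\le k$ with $j\le s$ is fixed, we abbreviate
$$T_n=T^+_{jk,n},\quad x_n=A^nQ_{jk}x,\quad x_n'=A^nQ_{j+1,k}x,\quad\Omega_n=\{x\in B:x_n\in B\}.$$
The sets $\Omega_n$ are closed, convex and decreasing. For $x\in B$ we have $x_n-x_n'=A^nP_jx$, of norm at most $\|A^nP_j\|\le1$. Since we use the maximum norm, $x_n\in B$ if and only if $x_n'\in B$. In particular, *if $\Gamma$ vanishes outside $B$, then $T_n\Gamma$ vanishes on $B\setminus\Omega_n$.*

**Lemma 4.** *Let $g\in\mathcal G$ with $\|Dg\|_*<\infty$, and let $h=Rg$. Then $h\in C^1(B)$, $h(0)=0$, $Dh(0)=0$, $\|Dh\|_B\lesssim\|Dg\|_*$, and*
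$$h\circ A-Ah=g\quad\text{on }B\cap A^{-1}B.\tag{3.2}$$
*Fix $j\le k$ with $j\le s$, and put $G_n=T_nDg$ and $U_n=T_nDh$. On $\Omega_n$,*
$$P_iU_n=-\sum_{t\ge n}A^{n-t-1}P_iG_t\qquad\text{if }\chi_i>\mu_{jk},\tag{3.3}$$
$$P_iU_n=A^nP_iU_0+\sum_{0\le t<n}A^{n-t-1}P_iG_t\qquad\text{for every }i.\tag{3.4}$$

*Proof.* If $\chi_i>\mu_{jk}$, then $\chi_i>\mu_{jl}$ for $j\le l\le k$. Since $\Delta_{jk}=\delta^+_{jk}-\delta^+_{j,k-1}$, the derivatives of the terms of the first series in (3.1) have total supremum norm $\lesssim\|Dg\|_*$. The second series is its mirror. Every term vanishes at $0$ together with its derivative. So both series converge in $C^1(B)$.

Shifting $n$ gives $h_{jk}\circ A-Ah_{jk}=\Delta_{jk}g$, and hence (3.2). Differentiating (3.2) at $x_t$ and $x'_t$ gives $U_{t+1}=AU_t+G_t$ on $\Omega_{t+1}$. This proves (3.4).

Like $\Delta_{uv}g(x)$, the value $h_{uv}(x)$ depends only on $Q_{uv}x$, and vanishes if $P_ux=0$ or $P_vx=0$. Hence $\delta^+_{jk}h=\sum_{l=j}^kh_{jl}$. If $\chi_i>\mu_{jk}$, each of the maps $P_ih_{jl}$ in this sum is given by the forward series. Adding them,
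$$P_i\delta^+_{jk}h=-\sum_{t\ge0}A^{-t-1}P_i(\delta^+_{jk}g)\circ A^t\quad\text{in }C^1(B).$$
Differentiate at $x_n$ and multiply on the right by $A^n$ to get (3.3). ∎

For $k>s$ and $T^-_{jk,n}$, the same proof gives
$$P_iU_n=\sum_{t>n}A^{t-n-1}P_iG_t\quad(\chi_i<\mu_{jk}),\qquad P_iU_n=A^{-n}P_iU_0-\sum_{0<t\le n}A^{t-n-1}P_iG_t .$$
These differ from the mirrors of (3.3) and (3.4) by one time step, which affects no estimate. We therefore write out only the estimates for $T^+$.

### The nonlinear equation

Let $F=A+f\in C^{1,\omega}(A)$. Replace $F$ by $r^{-1}F(r\,\cdot)$ with $r$ small. Then $f$ is defined on $2B$, and $Df$ has modulus $\nu_r(t)=L\omega(rt)$.

For $g$ as in Lemma 4, with $h=Rg$ and $\|Dh\|_B\le1$, put
$$H=\mathrm{id}+h,\qquad\mathcal Tg=\zeta\cdot(f\circ H)\in\mathcal G.$$
If $\mathcal Tg=g$, then (3.2) gives $H\circ A=F\circ H$ near $0$. Since $DH(0)=I$, the map $H^{-1}$ is a linearization. So it suffices to find a fixed point of $\mathcal T$.

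We have
$$D\mathcal Tg=M_1+M_2\,Dh,\qquad M_2=\zeta\,(Df\circ H),\quad M_1=M_2+(f\circ H)D\zeta.\tag{3.5}$$
Both $M_l$ are continuous and vanish at $0$ and outside $B$. Let $\tilde g$ be a second such map, with corresponding $\tilde h$ and $\tilde M_l$. Then, for $x,y\in B$,
$$\|M_l(x)-M_l(y)\|\lesssim\nu_r(|x-y|),\qquad\|M_l-\tilde M_l\|_B\lesssim\nu_r(\|h-\tilde h\|_B).\tag{3.6}$$
Indeed, $H$ is $2$-Lipschitz and $|f|,\|Df\|\lesssim\nu_r(1)$ on $2B$. By concavity, $\nu_r(2t)\le2\nu_r(t)$ and $t\nu_r(1)\le2\nu_r(t)$ for $t\le2$.

We shall estimate (3.5) with the following product rule, valid on $\Omega_n$:
$$T_n(MY)(x)=\big[M(x_n)-M(x_n')\big]\,Y(x_n')A^nQ_{j+1,k}+M(x_n)\,T_nY(x).\tag{3.7}$$

## 4. Sufficiency in Theorem 1

Assume $\mathrm D(\alpha_A,\gamma_A)$. Then $\alpha_A<1$, so there is no resonance. Hence
$$\mu_{jk}=\begin{cases}\chi_j-\eta,&k\le s,\\ \chi_j+\chi_k,&j\le s<k,\\ \chi_k+\eta,&s<j\end{cases}$$
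is a system of thresholds. Let $p=\max_ip_i$. For a nondecreasing function $\nu\ge0$ put
$$\Sigma(\nu)=\sum_{n\ge0}\langle n\rangle^{2p}\nu(\theta^n)+\sum_{\substack{j\le s,\ k\ge j\\ i:\,\chi_i>\mu_{jk}}}\ \sum_{n\ge0}N_i(-n)N_k(n)\,\nu(\|A^nP_j\|)+(\text{mirror of the second term}).$$

Then $\Sigma(\omega)<\infty$. The first series corresponds to $\mathrm D(0,2p)$, and $(0,2p_i)=\tau(i,i,i)\le(\alpha_A,\gamma_A)$ for each $i$. In the second term, the series with $i>k$ converge geometrically, and the others converge by Lemma 3.

**Lemma 5.** *Let $M$ be a continuous matrix function vanishing at $0$ and outside $B$. Suppose $\|M(x)-M(y)\|\le\nu(|x-y|)$ on $B$. Then, for $g$ as in Lemma 4,*
$$\|M\|_*\lesssim\Sigma(\nu),\qquad\|M\cdot D(Rg)\|_*\lesssim\Sigma(\nu)\,\|Dg\|_* .$$

*Proof.* Normalize $\|Dg\|_*=1$, and let $Y=I$ or $Y=D(Rg)$. Then $\|Y\|_B\lesssim1$ and $\|MY\|_B\lesssim\nu(1)\le\Sigma(\nu)$.

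Fix $j\le k$. If $j>s$, only indices $i>k$ satisfy $\chi_i>\mu_{jk}$. Then the trivial bound $\|T^+_{jk,n}(MY)\|_B\lesssim N_k(n)\|MY\|_B$ suffices.

Now let $j\le s$. Let $\iota$ be the least index with $\chi_\iota>\mu_{jk}$, and put $w(n)=N_\iota(-n)$. Since $N_i(-n)\lesssim w(n)$ for $i\ge\iota$, we must prove
$$\sum_nw(n)\|T_n(MY)\|_{\Omega_n}\lesssim\Sigma(\nu).$$
The first term of (3.7) is $\lesssim\nu(\|A^nP_j\|)N_k(n)$, so it contributes $\lesssim\Sigma(\nu)$. The second term is at most $\nu(|x_n|)\,\|T_nY(x)\|$.

*The case $Y=I$.* Here $T_nY=A^nP_j$. If $k\le s$, then $\iota=j$ and $|x_n|\le\theta^n$, so the contribution is $\lesssim\sum\langle n\rangle^{2p_j}\nu(\theta^n)$. If $k>s$, then $\iota>j$, and the contribution is $\lesssim\nu(1)\sum w(n)N_j(n)\lesssim\nu(1)$.

*The case $Y=D(Rg)$.* Here $T_nY=U_n$. Put $c_t=w(t)\|G_t\|_B$, so that $\sum c_t\le1$.

For $i<\iota$ use (3.4) and $w(n)\le w(t)w(n-t)$. The contribution of $P_iU_n$ is
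$$\lesssim\nu(1)\Big(\|U_0\|_B+\sum_tc_t\Big)\sum_{u\ge0}w(u)N_i(u)\lesssim\nu(1).$$

For $i\ge\iota$ use (3.3). If $t\ge n$ and $G_t(x)\ne0$, then $x\in\Omega_t$, so (2.1) bounds $|x_n|$. Thus, for all $x\in\Omega_n$,
$$\nu(|x_n|)\,\|P_iU_n(x)\|\lesssim\sum_{t\ge n}\nu\big(\theta^{\min(n,t-n)}\big)\,w(t-n)\,\|G_t\|_B .$$
Also $w(n)w(t-n)\le w(t)\langle\min(n,t-n)\rangle^p$. So the contribution is
$$\lesssim\sum_tc_t\cdot2\sum_{u\ge0}\langle u\rangle^p\nu(\theta^u)\lesssim\Sigma(\nu).\qquad∎$$

We use Darbo's fixed point theorem [D]. For a bounded subset $S$ of a Banach space, let $\mathfrak m(S)$ be the infimum of the numbers $\lambda$ such that $S$ has a finite cover by sets of diameter at most $\lambda$.

> *A continuous self-map $\mathcal T$ of a nonempty closed bounded convex set has a fixed point if, for some $c<1$, $\mathfrak m(\mathcal TS)\le c\,\mathfrak m(S)$ for all subsets $S$.*

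The space $X=\{g\in\mathcal G:\|Dg\|_*<\infty\}$ with norm $\|g\|_X=\|Dg\|_*$ is complete, by Fatou's lemma. Let $\mathcal B$ be a closed ball about $0$ in $X$, so small that $\|D(Rg)\|_B\le1$ on it.

By dominated convergence, $\Sigma(\nu_r)\to0$ as $r\to0$. So (3.5), (3.6) and Lemma 5 give $\mathcal T\mathcal B\subset\mathcal B$ for small $r$.

For $g,\tilde g\in\mathcal B$ write
$$D(\mathcal Tg-\mathcal T\tilde g)=M_2\,D(R(g-\tilde g))+(M_1-\tilde M_1)+(M_2-\tilde M_2)D\tilde h .$$
Put $\sigma=\|Rg-R\tilde g\|_B$. By (3.6), Lemma 5 applies to $M_l-\tilde M_l$ with $\nu(t)=C\nu_r(\min(t,\sigma))$. So, for a fixed small $r$,
$$\|\mathcal Tg-\mathcal T\tilde g\|_X\le\tfrac12\|g-\tilde g\|_X+\kappa(\sigma),\qquad\kappa(\sigma)=C'\,\Sigma\big(\nu_r(\min(\cdot,\sigma))\big).\tag{4.1}$$
By dominated convergence, $\kappa(\sigma)\to0$ as $\sigma\to0$. In particular $\mathcal T$ is continuous.

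By the Arzelà–Ascoli theorem, $R\mathcal B$ is totally bounded in $C^0(B)$. So any finite cover of a set $S\subset\mathcal B$ has a finite refinement on whose pieces $\sigma$ is as small as we like. Then (4.1) gives $\mathfrak m(\mathcal TS)\le\frac12\mathfrak m(S)$. Darbo's theorem provides a fixed point, which proves sufficiency. ∎

## 5. Necessity in Theorem 1

We need a fact from linear algebra. Let $q=(\dim E_i)^2$. For $Z\in\operatorname{End}(E_i)$ and every $n\ge1$,
$$\|Z\|\le2^q\max_{1\le l\le q}\|A^{ln}ZA^{-ln}\|.\tag{5.1}$$
Indeed, all $q$ eigenvalues of $Z\mapsto A^nZA^{-n}$ have modulus one. So its characteristic polynomial has constant term of modulus one, and coefficients bounded by binomial coefficients. The Cayley–Hamilton theorem gives (5.1).

Assume that $\mathrm D(\alpha_A,\gamma_A)$ fails. After passing to $A^{-1}$ if necessary, $\mathrm D(\tau(j,i,k))$ fails for a triple of one of these types:

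- **(I)** $j=i=k\le s$;
- **(II)** $j=i<k\le s$;
- **(III)** $j<i<k$, with $j\le s<k$ and $\chi_i\ge\chi_j+\chi_k$.

### The map

On $E_l$ write $A=e^{\chi_l}O(I+J)$, where $J$ is nilpotent and commutes with $O$, and the powers $O^n$, $n\in\mathbb Z$, are bounded. A vector or covector not annihilated by $J^{p_l}$ has $n$-th iterate of size $\asymp N_l(n)$. A nonzero one annihilated by $J$ has $n$-th iterate of size $\asymp e^{n\chi_l}$.

Choose $z\in E_j$, $v\in E_k$ and $\xi\in E_i^*$ of the first kind. The exception is type (III) with $\chi_i=\chi_j+\chi_k$, where we choose all three of the second kind. Put
$$z_n=A^nz,\quad v_n=A^nv,\quad\xi_n=\xi\circ A^{-n},\quad b_n=\|\xi_{n+1}\|\,|v_n|\,\omega(|z_n|).$$
Then
$$\sum_nb_n=\infty,\qquad\text{and in type (III)}\quad\sup_{n\ge0}\|\xi_n\|\,|v_n|\,|z_n|<\infty.\tag{5.2}$$
The divergence follows from Lemma 3(a), except in the resonant case. There $b_n\gtrsim1$, because $\omega(t)\gtrsim t$ near $0$.

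Choose unit vectors $e_n\in E_i$ with $\xi_{n+1}(e_n)=\|\xi_{n+1}\|$. Choose functionals $\ell_n=\ell_n\circ P_k$ of norm one with $\ell_n(v_n)=|v_n|$. Let $c=(1-\theta)/2$. For a set $\mathcal N\subset\mathbb N$ specified below, define
$$F=A+f,\qquad f(x)=\sum_{n\in\mathcal N}\omega(|z_n|)\,\zeta\Big(\frac{x-z_n}{c|z_n|}\Big)\,\ell_n(x-z_n)\,e_n .$$

On the support of the $n$-th term $f_n$, the number $|P_jx|$ lies in $[(1-c)|z_n|,(1+c)|z_n|]$. These intervals are disjoint, since $(1+c)\theta<1-c$. We have $\|Df_n\|\lesssim\omega(|z_n|)\to0$, so the series converges in $C^1$. By concavity,
$$\|Df_n(x)-Df_n(y)\|\lesssim\omega(|z_n|)\min\big(1,|x-y|/|z_n|\big)\le\omega(|x-y|).$$
At most two terms contribute to $Df(x)-Df(y)$. Hence $F\in C^{1,\omega}(A)$.

Suppose $F$ has a $C^1$ linearization $\Phi$. Since $D\Phi(0)$ commutes with $A$, we may assume $D\Phi(0)=I$. Put $\phi=P_i\Phi$. Choose $r_0>0$ so that
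$$\phi\circ F=A\phi\ \text{ on }r_0B,\qquad\|D\Phi-I\|\le\tfrac12\ \text{ on a ball containing }r_0B,\ A(r_0B),\ F(r_0B).\tag{5.3}$$
On that ball,
$$\xi_{n+1}\big(D\phi(x)e_n\big)\ge\tfrac12\|\xi_{n+1}\|.\tag{5.4}$$
Fix $n_0$ with $|z_{n_0}|<r_0$. Below, $n\ge n_0$.

### Type (I)

Let $\mathcal N$ be a union of infinitely many finite blocks of consecutive integers, each with $\sum b_n\ge1$. Space them so that $\mathcal N$ misses $[n,qn]$ whenever $n$ is the first integer after a block.

Put $K_n=D\phi(z_n)|_{E_i}$ and $W_n=A^{-n}K_nA^n$. We have $F(z_n)=z_{n+1}$. Differentiating $\phi\circ F=A\phi$ at $z_n$ gives $W_{n+1}=W_n$ for $n\notin\mathcal N$. For $n\in\mathcal N$ it gives
$$W_n-W_{n+1}=\omega(|z_n|)\,A^{-n-1}K_{n+1}e_n\,\ell_nA^n .$$
By (5.4), $\xi(W_nv)-\xi(W_{n+1}v)\ge b_n/2$ for $n\in\mathcal N$. Hence $\|W_n\|\to\infty$.

Now let $n$ be the first integer after a block. For $1\le l\le q$ we have $W_{ln}=W_n$, so $A^{ln}W_nA^{-ln}=K_{ln}$. Then (5.1) gives $\|W_n\|\le2^{q+1}$, a contradiction.

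### Types (II) and (III)

Take $\mathcal N=\mathbb N$. Since $j\ne k$ and $c<1/2$, the map $f$ vanishes on $E_j$ and on $\{|P_jx|\le|P_kx|\}$. For $t>0$,
$$f(z_n+tv_n)=t\,\zeta_n(t)\,\omega(|z_n|)\,|v_n|\,e_n,\qquad\zeta_n(t)=\zeta\Big(\frac{tv_n}{c|z_n|}\Big).$$

As long as $t|v_n|\le r_0$, define
$$S_n=\phi(z_n+tv_n)-\phi(z_n)-\phi(tv_n).$$
The Lipschitz bound on $\phi$ gives $|S_n|\le3\min(|z_n|,t|v_n|)$. With $y=z_{n+1}+tv_{n+1}$, the conjugacy equation gives
$$AS_n-S_{n+1}=\phi\big(y+f(z_n+tv_n)\big)-\phi(y).$$
By (5.4), $\xi_n(S_n)-\xi_{n+1}(S_{n+1})\ge\frac t2\zeta_n(t)b_n$. Suppose $t|v_n|\le r_0$ for $n_0\le n\le N$. Summing, we obtain
$$\frac12\sum_{n_0\le n<N}\zeta_n(t)\,b_n\le3\|\xi_{n_0}\|\,|v_{n_0}|+\frac{|\xi_N(S_N)|}t.\tag{5.5}$$

For each $n$ we have $\zeta_n(t)\to1$ as $t\to0$. To contradict (5.2), it therefore suffices to keep the last term of (5.5) bounded along a sequence with $t\to0$ and $N\to\infty$.

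*Type (III).* Here $|v_n|$ increases to infinity. Take $t=r_0/|v_N|$. The last term is at most $3\|\xi_N\||z_N||v_N|/r_0$, which is bounded by (5.2).

*Type (II).* Fix a small $t>0$, and take any $N$ so large that $|z_N|\le t|v_N|$. We show that $S_N=0$.

Let $y\in\{0,tv_N\}$, and let $u\in E_j$ with $|u|\le|z_N|$. The forward $A$-orbit of $u+y$ stays in $r_0B$, and $f$ vanishes on it. So $\phi(A^n(u+y))=A^n\phi(u+y)$ for all $n\ge0$. Differentiate in $u$. With $K=D\phi(u+y)|_{E_j}$ we get
$$A^nKA^{-n}=D\phi(A^n(u+y))|_{E_j}\longrightarrow I .$$
By (5.1) applied to $K-I$, we have $K=I$. Hence $\phi(z_N+y)-\phi(y)=z_N$ for both values of $y$, and $S_N=0$.

This completes the proof of Theorem 1. ∎

## 6. Proof of Theorem 2(1)

For $0<\beta<\alpha$ and $j\le k$ put
$$\rho^+_{jk}=(1+\beta)\chi_k-(\alpha-\beta)\chi_j^-,\qquad\rho^-_{jk}=(1+\beta)\chi_j+(\alpha-\beta)\chi_k^+ .$$
The hypothesis $\beta<\beta_A(\alpha)$ says that
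$$\chi_i>\rho^+_{jk}\quad\text{or}\quad\chi_i<\rho^-_{jk}\tag{6.1}$$
for all $i$ and all $j<k$. This also holds for $j=k$, because $\rho^+_{jj}<\rho^-_{jj}$.

**Thresholds.** Choose $\varepsilon>0$ smaller than all the nonzero numbers $|\chi_i-\rho^\pm_{jk}|$, and set
$$\mu_{jk}=\begin{cases}\rho^+_{jk}+\varepsilon,&k\le s,\\ \chi_j+\chi_k,&j\le s<k,\\ \rho^-_{jk}-\varepsilon,&s<j.\end{cases}$$
In the middle case $\rho^-_{jk}<\mu_{jk}<\rho^+_{jk}$. So, by (6.1) and the choice of $\varepsilon$, no $\mu_{jk}$ equals any $\chi_i$.

The family is monotone within each of the three ranges. For $k\le s$ we have $\rho^-_{jk}<\chi_j$, so (6.1) with $i=j$ gives $\mu_{jk}<\chi_j$. Likewise $\mu_{jk}>\chi_k$ for $j>s$. In the middle range $\chi_j<\mu_{jk}<\chi_k$. Hence $(\mu_{jk})$ is a system of thresholds.

Moreover,
$$\chi_i>\mu_{jk}\quad\Longrightarrow\quad\chi_i>\sigma_{jk}:=\rho^+_{jk}+\varepsilon.\tag{6.2}$$
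This is trivial for $k\le s$. Otherwise $\chi_i>\rho^-_{jk}-\varepsilon$, so $\chi_i\ge\rho^-_{jk}$, and (6.1) applies.

For $j\le s$, put $\sigma'_{jk}=\sigma_{jk}$ if $k\le s$, and $\sigma'_{jk}=\chi_k+\alpha\chi_j+\varepsilon$ if $k>s$. We drop the subscripts $jk$ and write $N_l=N_l(n)$. Then $\mu\le\sigma'\le\sigma$, and comparing exponents gives, for $n\ge0$,
$$N_j^\alpha N_k\lesssim e^{n\sigma'},\qquad N_j^{\alpha-\beta}N_k^{1+\beta}\lesssim e^{n\sigma},\qquad N_k^\beta e^{n\sigma'}\lesssim e^{n\sigma}.\tag{6.3}$$

**The norm.** For continuous $\Gamma$ vanishing outside $B$, define
$$\|\Gamma\|_{*,\beta}=\|\Gamma\|_B+[\Gamma]_{\beta,\mathbb R^d}+\max_{j\le s,\,k\ge j}\ \sup_{n\ge0}\Big(e^{-n\sigma'}\|T_n\Gamma\|_B+e^{-n\sigma}[T_n\Gamma]_{\beta,B}\Big)+(\text{mirror of the last term}).$$
For $j>s$ we have $\rho^+_{jk}=(1+\beta)\chi_k$, and $T^+_{jk,n}\Gamma$ trivially has $C^\beta(B)$ norm $\lesssim N_k^{1+\beta}\|\Gamma\|_{*,\beta}$.

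So (6.2) and its mirror give $\|\Gamma\|_*\lesssim\|\Gamma\|_{*,\beta}$. They also show that the series (3.1) converge geometrically in $C^{1,\beta}(B)$, with
$$\|Rg\|_{C^{1,\beta}(B)}\lesssim\|Dg\|_{*,\beta}.$$

**Lemma 6.** *Let $M$ be as in Lemma 5, with $\nu(t)=\kappa t^\alpha$, and let $g\in\mathcal G$ with $\|Dg\|_{*,\beta}<\infty$. Then*
$$\|M\|_{*,\beta}\lesssim\kappa,\qquad\|M\cdot D(Rg)\|_{*,\beta}\lesssim\kappa\,\|Dg\|_{*,\beta}.$$

*Proof.* Normalize $\|Dg\|_{*,\beta}=1$, and let $Y=I$ or $Y=D(Rg)$.

Suppose a continuous function on a convex set vanishes outside a closed convex subset. Then its Hölder seminorm equals its seminorm on that subset, as one sees by cutting segments where they leave the subset. So $MY$ has $C^\beta(\mathbb R^d)$ norm $\lesssim\kappa$, and it suffices to estimate $T_n(MY)$ on $\Omega_n$. All norms below are taken there, in the variable $x$.

Put $V=M(x_n)-M(x_n')$. Then $\|V\|\lesssim\kappa N_j^\alpha$ and $[V]_\alpha\lesssim\kappa N_k^\alpha$. By interpolation, $[V]_\beta\lesssim\kappa N_j^{\alpha-\beta}N_k^\beta$. Also $[Y(x_n')]_\beta\lesssim N_k^\beta$ and $N_j\lesssim1$. So the first term of (3.7) has supremum $\lesssim\kappa N_j^\alpha N_k$ and seminorm $\lesssim\kappa N_j^{\alpha-\beta}N_k^{1+\beta}$. By (6.3), these are the required bounds.

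For the second term, $\|M(x_n)\|\le\kappa$ and $[M(x_n)]_\beta\lesssim\kappa N_k^\beta$. By the last inequality of (6.3), it suffices to have
$$\|T_nY\|\lesssim e^{n\sigma'},\qquad[T_nY]_\beta\lesssim e^{n\sigma}.\tag{6.4}$$

Let $Y=D(Rg)$. By (6.2), each $\chi_i$ satisfies either $\chi_i>\sigma\ge\sigma'$ or $\chi_i<\mu\le\sigma'$. Use (3.3) in the first case and (3.4) in the second. Summing geometric series gives (6.4).

Let $Y=I$, so that $T_nY=A^nP_j$ is constant. If $k>s$, then $\chi_j<\sigma'$ and (6.4) holds. If $k\le s$, we estimate directly. The function $M(x_n)$ has $C^\beta$ norm $\lesssim\kappa N_k^\alpha$, and $N_k^\alpha N_j\lesssim N_j^\alpha N_k\lesssim e^{n\sigma'}$. ∎

Let $\mathcal B=\{g\in\mathcal G:\|Dg\|_{*,\beta}\le c_0\}$, with $c_0$ so small that $\|D(Rg)\|_B\le1$ on $\mathcal B$. By (3.5), (3.6) and Lemma 6 with $\kappa\lesssim Lr^\alpha$, we have $\mathcal T\mathcal B\subset\mathcal B$ for small $r$.

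The set $\mathcal B$ is convex. It is compact in the $C^1$ norm, by the Arzelà–Ascoli theorem and lower semicontinuity of $\|\cdot\|_{*,\beta}$. Each term of (3.1) depends continuously on $g$ in $C^1$, and the series converge uniformly over $\mathcal B$. So $R$ and $\mathcal T$ are continuous on $\mathcal B$ in the $C^1$ norm.

Schauder's theorem gives a fixed point $g$. The inverse of $\mathrm{id}+Rg$ is a $C^{1,\beta}$ linearization. ∎

## 7. Proof of Theorem 2(2)

If $\beta>\alpha$, take any $F\in C^{1,\alpha}(A)$ that is not $C^{1,\beta}$ near $0$. It cannot equal $\Phi^{-1}\circ A\circ\Phi$ with $\Phi\in C^{1,\beta}$.

Otherwise we may decrease $\beta$ and assume $\beta_A(\alpha)<\beta<\alpha$. Then there are $i$ and $j<k$ with
$$\rho^-_{jk}<\chi_i<\rho^+_{jk}.\tag{7.1}$$

Choose unit vectors $z\in E_j$, $v\in E_k$ and $u\in E_i$. Consider the nonzero points
$$A^n(az+bv),\qquad a,b\in\{-1,0,1\},\quad n\in\mathbb Z.$$
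The ratio $|A^nv|/|A^nz|$ grows by a factor of at least $e^{\chi_k-\chi_j-2\eta}>1$ at each step. So a narrow cone around the ray through $z+v$ contains none of these points except $z+v$.

Let $\psi$ be supported in this cone, smooth away from $0$, and positively homogeneous of degree $1+\alpha$, with $\psi(z+v)=1$. Then
$$F(x)=Ax+\psi(x)u$$
belongs to $C^{1,\alpha}(A)$.

Suppose $F$ has a $C^{1,\beta}$ linearization $\Phi$. Normalize it as in (5.3) and put $\phi=P_i\Phi$. With $c_{\pm1}=1$ and $c_0=-2$, define for small $r>0$
$$S_n=\sum_{a,b\in\{-1,0,1\}}c_ac_b\,\phi\big(rA^n(az+bv)\big).$$
Here $n$ ranges over the interval of times for which the nine points lie in $r_0B$.

The sum $S_n$ is a second difference in each of two directions. Hence
$$|S_n|\lesssim\big(r\min(|A^nz|,|A^nv|)\big)^{1+\beta}.$$
The conjugacy equation gives $S_{n+1}=AS_n$ for $n\ne0$. For $n=0$, with $y=rA(z+v)$, it gives
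$$|AS_0-S_1|=|\phi(y+r^{1+\alpha}u)-\phi(y)|\ge\tfrac12r^{1+\alpha}.\tag{7.2}$$

Going backward, $S_0=A^nS_{-n}$ for $n\ge0$, so
$$|S_0|\lesssim r^{1+\beta}N_i(n)N_k(-n)^{1+\beta}.$$
If $j>s$, every $n\ge0$ is allowed. Since $\chi_i<\rho^+_{jk}=(1+\beta)\chi_k$, we get $S_0=0$. If $j\le s$, we may take $n$ with $rN_j(-n)\asymp1$. Then $n\to\infty$ as $r\to0$, and by (7.1),
$$r^{-1-\alpha}|S_0|\lesssim N_i(n)N_k(-n)^{1+\beta}N_j(-n)^{\alpha-\beta}=e^{n(\chi_i-\rho^+_{jk})+o(n)}\longrightarrow0 .$$

Going forward, $S_1=A^{1-n}S_n$ for $n\ge1$, so
$$|S_1|\lesssim r^{1+\beta}N_i(-n)N_j(n)^{1+\beta}.$$
If $k\le s$, every $n\ge1$ is allowed, and $\chi_i>\rho^-_{jk}=(1+\beta)\chi_j$ gives $S_1=0$. If $k>s$, take $n$ with $rN_k(n)\asymp1$. Then
$$r^{-1-\alpha}|S_1|\lesssim e^{n(\rho^-_{jk}-\chi_i)+o(n)}\longrightarrow0.$$

Thus $S_0$ and $S_1$ are both $o(r^{1+\alpha})$, which contradicts (7.2). ∎
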